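# Siu's analyticity theorem for almost complex manifolds and semi-calibrated currents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the upper level sets of the Lelong numbers of a closed positive current on a smooth almost complex manifold are $J$-analytic, in every dimension and bidimension. Bellettini's construction of an almost complex structure from a semi-calibration then gives the same theorem for every semi-calibration of degree two and its powers. As consequences, singular sets and finite intersections of pseudoholomorphic subvarieties are subvarieties, and the Rivière–Tian conjecture on the singular set of pseudoholomorphic maps holds for all closed almost Kähler targets.

## 1. Introduction

Let $(M,J)$ be a smooth almost complex manifold of real dimension $2n$, with a Hermitian metric $g$ and $\omega=g(J\cdot,\cdot)$. For a covector $\alpha$ put $\alpha^c=-\alpha\circ J$, and let $d^cf=(df)^c$.

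A *positive $2p$-cycle* is a closed real current $T$ of bidimension $(p,p)$ that is nonnegative on test forms $\alpha_1\wedge\alpha_1^c\wedge\dots\wedge\alpha_p\wedge\alpha_p^c$. It need not be rectifiable. Put $\|T\|=T\llcorner\omega^p/p!$ and
$$\Theta(T,x)=\lim_{r\to0}\frac{p!\,\|T\|(B_r(x))}{\pi^pr^{2p}},\qquad E_c(T)=\{x:\Theta(T,x)\ge c\}.$$
This limit, the Lelong number, exists (see [E, §4]).

A *holomorphic cycle* of dimension $q$ is an integer rectifiable $2q$-cycle whose tangent planes are complex and positively oriented. A *subvariety of dimension $\le q$* is a closed set that is locally a finite union of supports of holomorphic cycles of dimensions between $0$ and $q$. For integrable $J$ these are the analytic sets, by King's theorem [Kg].

### Previous results

**Level sets.** For integrable $J$, Siu [Siu] proved that $E_c(T)$ is analytic. Elkhadhra [E, Problems P1, P2] asked whether $E_c(T)$ is always $J$-analytic, and what can be said about singular loci. Bellettini [B2] proved an infinitesimal version for $p=1$. He noted that the known proofs use plurisubharmonic potentials, which are unavailable here. A Siu-type decomposition on tamed four-manifolds is treated in [TWZZ]. In general it was known that $E_c(T)$ has locally finite $\mathcal H^{2p}$-measure.

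**Integral cycles.** Holomorphic cycles of dimension one have isolated singularities [Ta, RT2, DSS]. In dimension $q$, the singular set has Hausdorff dimension at most $2q-2$ [Sp] and is countably $(2q-2)$-rectifiable [MPSS]. Zhang [Z] treated intersections of compact almost complex submanifolds of real dimension four and real codimension two.

**Maps.** Rivière and Tian conjectured that the singular set of a locally approximable pseudoholomorphic map has locally finite $\mathcal H^{2n-4}$-measure [RT1, RT2, CR]. They proved this for $n=2$ and projective targets. Caniato [C] recently proved countable $(2n-4)$-rectifiability for projective targets. He lists local finiteness as open for $n>2$, even for real-analytic $J$.

### New results

**Theorem A.** *If $T$ is a positive $2p$-cycle on $(M,J)$ and $c>0$, then $E_c(T)$ is a subvariety of dimension $\le p$. Every finite intersection of such sets is also a subvariety.*

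**Theorem B.**

1. *Finite intersections of subvarieties are subvarieties.*
2. *The singular set of a holomorphic cycle of dimension $q\ge1$ is a subvariety of dimension $\le q-1$. In particular, it has locally finite $\mathcal H^{2q-2}$-measure.*
3. *Every subvariety $\mathcal V$ of dimension $\le p$ is $J$-analytic in the sense of [E]: there are closed sets $\emptyset=\mathcal V_{-1}\subset\dots\subset\mathcal V_p=\mathcal V$ such that $\mathcal V_j\setminus\mathcal V_{j-1}$ is a smooth almost complex submanifold of complex dimension $j$, with $\mathcal H^{2j}$-measure locally finite in $M$.*

These two theorems answer both of Elkhadhra's problems.

**Theorem C.** *Let $\varpi$ be a smooth $2$-form of comass at most one on a Riemannian manifold. Let $T$ be a $2p$-cycle of locally finite mass, not necessarily rectifiable, semi-calibrated by $\varpi^p/p!$. For $c>0$, the set where $T$ has density at least $c$ is locally a finite union of supports of integral cycles semi-calibrated by the forms $\varpi^q/q!$, $0\le q\le p$.*

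**Theorem D.** *Let $(N,J_N,\omega_N)$ be a closed almost Kähler manifold and $n\ge2$. Suppose $u\in W^{1,2}_{\rm loc}(M,N)$ satisfies $du\circ J=J_N\circ du$ and $d(u^*\omega_N)=0$. (The last condition holds if $u$ is locally a strong limit of smooth maps.) Then $\operatorname{Sing}u$ is a subvariety of dimension $\le n-2$. In particular, it has locally finite $\mathcal H^{2n-4}$-measure.*

### Method

The idea of [B1] is to take the polar part of a semi-calibration on a spectral subspace. This turns the semi-calibrated problem into an almost complex one (§7).

To solve that problem, we use closed $2$-forms that are close to semipositive forms in the latter's own, possibly degenerate, metric. In this class we construct versions of Skoda's potential [Sk], Kiselman's attenuation of singularities [Ki], and El Mir's restriction theorem [EM]. We then lower the dimension by a self-intersection, in the spirit of Demailly [D]. No holomorphic functions are used.

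Holomorphic cycles have locally bounded mean curvature, with a bound independent of the cycle (see [MPSS, §2]). The monotonicity formula, Allard's theorem [Si] and elliptic regularity therefore give the following local facts for a holomorphic cycle $Z$ of dimension $q$.

- **(H1)** $\operatorname{spt}Z=E_1(Z)$. For $x\in\operatorname{spt}Z$ and $r\le r_0$ we have $\|Z\|(B_r(x))\ge c_0r^{2q}$, with $c_0,r_0>0$ independent of $Z$.
- **(H2)** There is $\varepsilon_A>0$ such that $\operatorname{spt}Z$ is a smooth submanifold near each of its points of density less than $1+\varepsilon_A$.

Throughout, $C_n$ denotes constants depending only on $n$, and $\delta>0$ is small in terms of $n$. Other constants may depend on the currents, the levels and $\delta$. They never depend on the regularization parameter $\varepsilon$.

## 2. Linear algebra

A real $2$-form $H$ on a complex vector space is *semipositive* if it is $J$-invariant and $|X|_H^2:=H(X,JX)\ge0$. For a real $2$-form $B$, write $B\prec H$ if
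$$|B(X,Y)|\le|X|_H|Y|_H\quad\text{for all }X,Y.$$
This relation is preserved by sums and by complex linear pull-backs. We have $H\prec H$ and $\alpha\wedge\beta\prec\alpha\wedge\alpha^c+\beta\wedge\beta^c$.

Call $\Phi$ *$\delta$-positive, with model $H$*, if $\Phi-H\prec\delta H$. These forms make up a closed convex cone.

**Lemma 1.** *On $\mathbb C^N$, if $B_i\prec H_i$ for $1\le i\le N$, then $|B_1\wedge\dots\wedge B_N|\le C_N\,H_1\wedge\dots\wedge H_N$.*

*Proof.* We use the scaling familiar from mixed discriminants [G]. By approximation, assume the $H_i$ are positive definite. The function $\det(\sum e^{s_i}H_i)$ is proper on $\{\sum s_i=0\}$, so it has a minimum there. Multiply $B_i$ and $H_i$ by the minimizing $e^{s_i}$. Neither side of the inequality changes.

Take $\sum H_i$ as the metric. The Lagrange condition gives $\operatorname{tr}H_i=1$ for every $i$, and the left side is at most $C_N$.

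The tuples of semipositive forms with sum $I$ and traces $1$ form a compact set. It therefore suffices to show that their product is strictly positive. The sum of any $k$ of them is at most $I$ and has trace $k$, so it has rank at least $k$. Write $H_i=\sum_j\alpha_{ij}\wedge\alpha_{ij}^c$. By Rado's theorem on independent transversals, some choice $\alpha_{1j_1},\dots,\alpha_{Nj_N}$ is independent over $\mathbb C$. This term of the product is positive, and all other terms are nonnegative. ∎

Let $F$ have complex dimension $n$, with a positive volume vector $\mathrm{vol}$. A $2q$-vector is *$\delta$-positive* if it lies in the closed convex cone generated by the vectors $\tau$ defined by
$$\Psi(\tau)=\Psi\wedge\Phi_1\wedge\dots\wedge\Phi_{n-q}(\mathrm{vol}),\qquad\Phi_i\ \ \delta\text{-positive}.$$
Complex $q$-planes are $\delta$-positive. Contraction with a $\delta$-positive form preserves $\delta$-positivity.

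**Lemma 2.** *Let $\tau$ be a $\delta$-positive $2q$-vector in $F$, and let $B_i\prec H_i$.*

(a) $|B_1\wedge\dots\wedge B_q(\tau)|\le C_nH_1\wedge\dots\wedge H_q(\tau)$. *In particular the right side is nonnegative, and $|\tau|\le C_n\omega^q(\tau)$ for any Hermitian metric.*

(b) *If the $\Phi_i$ are $\delta$-positive with models $H_i$, then $\Phi_1\wedge\dots\wedge\Phi_q(\tau)$ lies between $\frac12$ and $2$ times $H_1\wedge\dots\wedge H_q(\tau)$.*

(c) *With $\Pi=H_2\wedge\dots\wedge H_q$,*
$$|\alpha\wedge\beta\wedge B_2\wedge\dots\wedge B_q(\tau)|^2\le C_n\,(\alpha\wedge\alpha^c\wedge\Pi)(\tau)\,(\beta\wedge\beta^c\wedge\Pi)(\tau).$$

(d) *If $\tau\ne0$ is simple, its plane is complex and positively oriented.*

(e) *If $\Omega$ is $\delta$-positive on $F'\oplus F$, then $(X,Y)\mapsto\Omega^{q+1}(X\wedge Y\wedge\tau)$ is $C_n\delta$-positive on $F'$.*

*Proof.* In (a), (b) and (e) it suffices to treat generators $\tau$. By Lemma 1 and multilinear expansion, a top-degree product of $\delta$-positive forms is $1+O(\delta)$ times the product of their models. This and Lemma 1 give (a) and (b). For (c), apply (a) to $(s\alpha)\wedge(\beta/s)$ and optimize in $s$.

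For (d), let $\alpha$ vanish on the plane. Then $\alpha\wedge\alpha^c\wedge\omega^{q-1}(\tau)=0$. Applying (c) to $\alpha^c$ gives $\alpha^c\wedge\Psi(\tau)=0$ for every $\Psi$. Hence $\alpha^c$ vanishes on the plane, which is therefore complex. The orientation follows from (a).

In (e) the form is $\Phi_0\wedge\dots\wedge\Phi_n(X\wedge Y\wedge\mathrm{vol})$, where the $\Phi_i$ are $\delta$-positive on $F'\oplus F$. Replacing each $\Phi_i$ by its model $H_i$ gives a semipositive form $H^*$ on $F'$. It suffices to show, for $B_i\prec H_i$, that
$$|B_0\wedge\dots\wedge B_n(X\wedge Y\wedge\mathrm{vol})|\le C_n|X|_{H^*}|Y|_{H^*}.$$
Pull back to $\mathbb C^2\oplus F$ by $e_1\mapsto X$, $e_2\mapsto Y$. Apply Lemma 1 with the extra factor $dy_1\wedge dy_2\prec dx_1\wedge dy_1+dx_2\wedge dy_2$. This bounds the left side by $C_n(|X|_{H^*}^2+|Y|_{H^*}^2)$. Now replace $(X,Y)$ by $(sX,Y/s)$ and optimize. ∎

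Positivity as defined in §1 is weak positivity, which need not imply $\delta$-positivity. For positive vectors we use the following lemma instead.

**Lemma 3.** *Let $\tau$ be a positive $(p,p)$-vector in a Hermitian space $(F,H)$ of dimension greater than $p$. Then, for $U\in F$ and with dimensional constants,*
$$|\tau|_H\le CH^p(\tau),\qquad|U\wedge\tau|_H^2\le C\,H^p(\tau)\,H^{p+1}(U\wedge JU\wedge\tau).$$

*Proof.* The products $\Psi=\alpha_1\wedge\alpha_1^c\wedge\dots\wedge\alpha_k\wedge\alpha_k^c$ of unit covectors span the real $(k,k)$-forms. Moreover $H^k-\Psi$ is a nonnegative combination of such products. Taking $k=p$ gives the first inequality.

For $k=p+1$, the form $(U,U')\mapsto\Psi(U\wedge U'\wedge\tau)$ is semipositive. By Cauchy–Schwarz, for unit $U'$ its square is at most $C\,H^{p+1}(U\wedge JU\wedge\tau)H^p(\tau)$. The contractions $\iota_{U'}\Psi$ span the real forms of type $(p+1,p)+(p,p+1)$, which gives the second inequality. ∎

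## 3. A substitute for the plurisubharmonic potential

We work near one point, taken as the origin of $\mathbb C^n$. Write $J(x)=A(x)^{-1}iA(x)$ and $g_x=|A(x)\cdot|^2$, with $A(0)=I$. After a dilation,
$$\|A-I\|_{C^2(B_4)}\le\delta.$$
Further dilations preserve this bound. So we may assume that any finitely many germs of currents at $0$ are defined on $B_4$. The standard symplectic form $\omega_0=d\lambda_0$ is $C_n\delta$-positive with model $\omega$.

A current $S$ of locally finite mass is *$\delta$-positive* if its polar vector is $\delta$-positive almost everywhere. If $S$ has dimension $2q$, put $\|S\|=S\llcorner\omega^q/q!$ and $S=\vec S\|S\|$, so that $|\vec S|\le C_n$. This class is closed under restriction to Borel sets and under weak limits with locally bounded mass.

In §§3–5, **$T$ is a $2p$-cycle that is either positive or $\delta$-positive.**

### 3.1. A two-point form

Let $x\in B_2$ and $y\in B_4$. In the coordinate $\xi=A(x)(y-x)$, expand
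$$J(y)Y=iY+Q_1(\xi,Y)+Q_2(\xi,Y)+O(\delta|\xi|^2|Y|),$$
where $Q_1$ is complex linear and $Q_2$ is antilinear in $\xi$. Both are antilinear in $Y$, because $J^2=-1$. Set
$$w(x,y)=\xi+\tfrac1{2i}Q_1(\xi,\xi)+\tfrac1{4i}Q_2(\xi,\xi).$$
Then $|w|$ is comparable to $|y-x|$, and
$$d_yw(JY)-i\,d_yw(Y)=\tfrac12\big(Q_2(\xi,Y)-Q_2(Y,\xi)\big)+O(\delta|\xi|^2|Y|).$$
The first term is $O(\delta|\xi\wedge Y|)$, where the exterior product is over $\mathbb C$. Also $d_xw(X)=-A(x)X+O(\delta|\xi||X|)$.

For $z\in\mathbb C$ with $|z|\le1$ and a parameter $0<\varepsilon\le1$, put
$$W(x,y,z)=(w,z,\varepsilon)\in\mathbb C^{n+2},\qquad\rho=|W|.$$
Give $(x,y,z)$-space the product almost complex structure. For $V=(X,Y,\dot z)$, the estimates above give
$$|dW(JV)-i\,dW(V)|\le C_n\delta\big(\rho|X|+\rho^2|Y|+|W\wedge dW(V)|\big)\le C_n\delta\rho|V|.\tag{1}$$
Let $\lambda=\sum(x_jdy_j-y_jdx_j)$ on $\mathbb C^{n+2}$, and define
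$$\eta=(1+\rho^{-2})W^*\lambda+\lambda_0(x),\qquad\Omega=d\eta.$$
Then $|\eta|\le C/\rho$ and $|\Omega|\le C/\rho^2$.

At a given point, choose unitary coordinates $Z_0,\dots,Z_{n+1}$ in which $W=(\rho,0,\dots,0)$. Write $W^*dZ_j/\rho=u_j+iv_j$. Then
$$\Omega=2\sum_{j\ge1}u_j\wedge v_j+2\rho^2\sum_{j\ge0}u_j\wedge v_j+\omega_0(x).$$
Let $H$ be the form obtained by replacing $v_j$ by $u_j^c$ and $\omega_0$ by $\omega$. By (1), $|v_j-u_j^c|\le C_n\delta$. Hence
$$|V|_H^2\ \text{ is comparable to }\ \rho^{-4}|W\wedge dW(V)|^2+|V|^2.\tag{2}$$
Using (1) again, $\Omega-H$ is a sum of at most $C_n$ terms $\alpha\wedge e$ with
$$|\alpha(V)|\le|V|_H,\qquad|e(V)|\le C_n\delta\,(|X|+\rho|V|_H).\tag{3}$$
In particular, $\Omega$ is $C_n\delta$-positive with model $H$.

Fix $\chi\in C_c^\infty(B_4)$ with $0\le\chi\le1$ and $\chi=1$ on $B_3$. Let $T$ act in the variable $y$. Lemma 2 or Lemma 3, followed by Stokes' theorem, gives
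$$\int\chi H^p(\vec T)\,d\|T\|\le2T(\chi\Omega^p)=-2T(d\chi\wedge\eta\wedge\Omega^{p-1})\le C.\tag{4}$$
(The bound is trivial for $p=0$.) Take $z=0$ and $\varepsilon=r$. By (2), $H\ge r^{-2}\omega/C$ in the $y$-directions on $B_r(x)$. Thus
$$\|T\|(B_r(x))\le Cr^{2p}\qquad(x\in B_2,\ r\le1).\tag{5}$$

### 3.2. Integration over $T$

For a form $\Psi$ with compact support in $y$, define a form in $(x,z)$ by
$$I(\Psi)(U_1,\dots,U_k)=(2\pi)^{-p}\int\Psi(U_1\wedge\dots\wedge U_k\wedge\vec T)\,d\|T\|(y).$$
Since $T$ is closed, $dI=Id$. Let $\lambda_1$ be the rotation-invariant linear primitive of the standard symplectic form in $(x,z)$. Put
$$\Lambda=I(\chi\,\eta\wedge\Omega^p)+C_0\lambda_1,\qquad\mathcal G=d\Lambda.$$

**Lemma 4.** *For $C_0$ large, independently of $\varepsilon$, the form $\mathcal G$ is $C_n\delta$-positive with a positive definite model.*

*Proof.* We have $\mathcal G=I(\chi\Omega^{p+1})+O(1)+C_0\,d\lambda_1$, because $\rho$ is bounded below on $\operatorname{spt}d\chi$. If $T$ is $\delta$-positive, Lemma 2(e) finishes the proof.

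Suppose $T$ is positive. Put $\tau=\vec T(y)$, and let $U,U'$ be vectors in $(x,z)$-space. The form $\Omega^{p+1}-H^{p+1}$ is a sum of terms $e\wedge\Psi$, with $e$ as in (3) and $|\Psi|_H\le C_n$. By Hahn–Banach, $e=e'+e''$ with
$$|e'(V)|\le C_n\delta\rho|V|_H,\qquad|e''(V)|\le C_n\delta|X|.$$
Now $\rho|U|_H\le C_n|U|$, and $e''$ vanishes in the $y$-directions. Therefore
$$|(\Omega^{p+1}-H^{p+1})(U\wedge U'\wedge\tau)|\le C_n\delta\big(|U|\,|U'\wedge\tau|_H+|U'|\,|U\wedge\tau|_H\big).$$
Let $\hat\omega$ be the Hermitian form of $(x,z)$-space. Lemma 3 and (4) give
$$I(\chi\Omega^{p+1})-I(\chi H^{p+1})\prec C_n\delta\,\big(I(\chi H^{p+1})+C\hat\omega\big).$$
For large $C_0$, the form $I(\chi H^{p+1})+C_0\hat\omega$ is the required model. ∎

Write $z=e^{t+i\theta}$ and $r=e^t$. The form $\Lambda$ is invariant under rotation of $z$. Define
$$m(x,t)=m_\varepsilon(x,t)=\Lambda(\partial_\theta).$$
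Then $m_t=\mathcal G(\partial_t,\partial_\theta)>0$. For fixed $\varepsilon$, $m\to0$ as $t\to-\infty$, since $\Lambda$ is smooth at $z=0$.

We have $\eta\wedge\Omega^p=\rho^{-2p-2}W^*(\lambda\wedge(d\lambda)^p)+O(\rho^{-2p})$. Also $W^*\lambda(\partial_\theta)=r^2$, and $W^*d\lambda=2\omega+O(\rho)$ in the $y$-directions. Hence
$$(\eta\wedge\Omega^p)(\partial_\theta\wedge\vec T)=2^pp!\,r^2\rho^{-2p-2}+O(r\rho^{-2p}).$$
Integrating with (5), we obtain
$$m_\varepsilon(x,\log r)=D_\varepsilon(x,r)+O(\sqrt r),\qquad D_\varepsilon(x,r):=\frac{p!}{\pi^p}\int\frac{\chi\,r^2\,d\|T\|}{(|w|^2+r^2+\varepsilon^2)^{p+1}}.\tag{6}$$
The bound (5) also gives
$$D_\varepsilon\le C,\qquad|\nabla_xD_\varepsilon|+|\partial_\varepsilon D_\varepsilon|\le C/r.\tag{7}$$

Monotonicity of $m$ implies $D_0(x,r)\le D_0(x,r')+C\sqrt{r'}$ for $r\le r'$. So
$$\lim_{r\to0}D_0(x,r)=\inf_{r}\big(D_0(x,r)+C\sqrt r\big)\tag{8}$$
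exists and is upper semicontinuous in $x$. It equals the usual density of $\|T\|$ wherever that exists, because $\int_{\mathbb C^p}(1+|w|^2)^{-p-1}=\pi^p/p!$. For $\delta$-positive $T$ we take (8) as the definition of $\Theta(T,x)$. This quantity is local, monotone in $\|T\|$, and unaffected by our dilations.

By (5), the region $|y-x|>Kr$ contributes at most $CK^{-2}$ to $D_\varepsilon$. So for each $a>0$ there is $K$ such that
$$D_\varepsilon(x,r)\ge a/2,\quad r\le1/K\quad\Longrightarrow\quad\|T\|(B_{Kr}(x))\ge r^{2p}/K.\tag{9}$$
In particular, $\|T\|$ has uniformly positive lower density on $E_a(T)$, and
$$\mathcal H^{2p}\llcorner E_a(T)\le C\|T\|.\tag{10}$$

### 3.3. The potential

**Proposition 5.** *Let $a>0$ and $\kappa(m)=(m-a)_+^3$. For a suitable constant $C_2\ge1$, the function*
$$f=f_\varepsilon=C_2+\int_{-\infty}^0\kappa(m_\varepsilon(\cdot,t))\,dt$$
*has the following properties on $B_2$.*

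- **(P1)** *There is a $C^1$ one-form $\gamma$ such that $G=d\gamma$ is $C_n\delta$-positive, and $\beta=\gamma+d^cf$ satisfies $\beta(X)^2\le C_n\delta^2f\,G(X,JX)$.*
- **(P2)** *The $f_\varepsilon$ are locally bounded outside $E_a(T)$, uniformly in $\varepsilon$.*
- **(P3)** *For $c>a$ there is $k_0>0$ such that, for all $x_1\in E_c(T)$,*
$$f_\varepsilon(x)\ge k_0\log\frac1{|x-x_1|+\varepsilon}-C.$$

We call $f$ the *potential of $T$ at level $a$*.

*Proof.* Let $d$ now act in $x$ only. Write
$$\mathcal G=\Gamma-dt\wedge b+(dm+m_tdt)\wedge d\theta,$$
where $\Gamma$ and $b$ are forms in $x$ depending on $t$. Closedness gives $\partial_t\Gamma=-db$. Put
$$\alpha_1=\mathcal G(\cdot,\partial_\theta)=dm+m_tdt,\qquad\alpha_2=\mathcal G(\partial_t,\cdot)=m_td\theta-b,$$
$$R=\mathcal G-\frac{\alpha_1\wedge\alpha_2}{m_t}=\Gamma+\frac{dm\wedge b}{m_t}.$$

Let $\hat H$ be the model of $\mathcal G$. Lift each $X$ to the vector $\hat X$ that is $\hat H$-orthogonal to $\partial_t$ and $\partial_\theta$. This lift is complex linear. Since $|\partial_t|^2_{\hat H}\le2m_t$, Lemma 4 gives
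$$|\alpha_i(\hat X)|\le C_n\delta\sqrt{m_t}\,|\hat X|_{\hat H}.$$
As $R$ is a form in $x$ alone, it is $C_n\delta$-positive with model $\hat H(\hat X,\hat Y)$. Since $\alpha_1^c-\alpha_2=d^cm+b$, we also get
$$(d^cm+b)(X)^2\le C_n\delta^2m_tR(X,JX).\tag{11}$$

Define $\gamma=\int_{-\infty}^0\kappa'(m)\,b\,dt+C_1\lambda_0$. For fixed $\varepsilon$, the integrand vanishes for very negative $t$. Integration by parts in $t$ gives
$$G=\int_{-\infty}^0\kappa''(m)\,m_tR\,dt+\Big[C_1\omega_0-\kappa'(m)\Gamma|_{t=0}\Big].$$
The term at $t=0$ is uniformly bounded, because $\rho\ge1$ there. For large $C_1$, the bracket is $C_n\delta$-positive and is at least $|X|^2$ on $(X,JX)$. Thus $G$ is $C_n\delta$-positive.

Next, $\beta=\int\kappa'(m)(d^cm+b)\,dt+C_1\lambda_0$. Use Cauchy–Schwarz, (11), and the identity $\kappa'^2=\frac32\kappa\kappa''$. They give
$$\beta(X)^2\le C_n\delta^2\Big(\int\kappa(m)\,dt\Big)G(X,JX)+C|X|^2.$$
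This proves (P1) for large $C_2$.

If $\Theta(T,x_1)<a$, then (6)–(8) and $D_\varepsilon\le D_0$ give an $r$ such that $m_\varepsilon(x,\log r)<a$ for all $\varepsilon$ and all $x$ near $x_1$. Monotonicity in $t$ gives (P2).

If $x_1\in E_c(T)$, take $r=K(|x-x_1|+\varepsilon)$. By (6)–(8),
$$m_\varepsilon(x,\log r)\ge c-C\sqrt r-C/K\ge(a+c)/2$$
when $K$ is large and $r$ is small. Monotonicity gives (P3). ∎

## 4. The potential along another cycle

Let $S$ be a $\delta$-positive $2q$-cycle with $q\ge1$. It also satisfies the growth bound (5). Integrals in §§4–5 are with respect to $\|S\|$. Put
$$\langle\Phi\rangle=\Phi\wedge\omega_0^{q-1}(\vec S),\qquad|\alpha|_S^2=\langle\alpha\wedge\alpha^c\rangle.$$
By Lemma 2, $|\cdot|_S$ is a seminorm with $|\alpha^c|_S=|\alpha|_S$, and
$$|\langle\alpha\wedge\alpha'\rangle|\le C_n|\alpha|_S|\alpha'|_S,\qquad|\alpha\wedge\Psi(\vec S)|\le C_n|\alpha|_S|\Psi|.$$
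By (P1), $|\beta|_S^2\le C_n\delta^2f\langle G\rangle$. Since $S$ is closed, $\int\langle d\alpha\rangle=0$ for every compactly supported $C^1$ one-form $\alpha$.

**Lemma 6.** *For $0\le s<1$ and $\zeta\in C^1_c(B_2)$,*
$$\int\zeta^2f^{s-2}\big(|df|_S^2+|\gamma|_S^2\big)\le\frac{C_n}{(1-s)^2}\int f^s|d\zeta|_S^2.$$

*Proof.* Taking $\alpha=\zeta^2f^{s-1}\gamma$ gives
$$\int\zeta^2f^{s-2}\big(f\langle G\rangle+(1-s)|df|_S^2\big)=(1-s)\int\zeta^2f^{s-2}\langle df\wedge\beta\rangle-2\int\zeta f^{s-1}\langle d\zeta\wedge\gamma\rangle.$$
The first term on the right is at most $C_n\delta$ times the left side, so it can be absorbed. Now use $|\gamma|_S^2\le2|df|_S^2+f\langle G\rangle$ and Cauchy–Schwarz. ∎

**Lemma 7.** *For every $c>0$, the current $S\llcorner E_c(T)$ is closed in $B_2$.*

*Proof.* Fix a smooth $\varphi:\mathbb R\to[0,1]$ that is $0$ on $(-\infty,\frac12]$ and $1$ on $[1,\infty)$. Take the potential at a level $a<c$. For small $\varepsilon$, set
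$$N=(\log\log\tfrac1\varepsilon)^{1/2},\qquad\varphi_\varepsilon=\varphi(N^{-1}\log f_\varepsilon).$$
By (P2) and (P3), $\varphi_\varepsilon\to1$ on $E_c(T)$ and $\varphi_\varepsilon\to0$ outside $E_a(T)$. For a test form $\Psi$, Lemma 6 with $s=0$ gives
$$|S(\varphi_\varepsilon\,d\Psi)|=|S(d\varphi_\varepsilon\wedge\Psi)|\le C/N\to0.$$
Hence $|(S\llcorner E_c(T))(d\Psi)|\le C_n\int_{E_a(T)\setminus E_c(T)}|d\Psi|$. Let $a\uparrow c$. ∎

**Lemma 8.** *In $B_2$, the current $S\llcorner E_c(S)$ has the same support as a holomorphic cycle of dimension $q$ and multiplicity one.*

*Proof.* By Lemma 7, $S_c=S\llcorner E_c(S)$ is a cycle. By (9) and differentiation of measures, it has positive lower density at $\|S_c\|$-almost every point. A locally normal current with positive upper density almost everywhere is rectifiable with real multiplicity [Si, Theorem 32.1].

The tangent planes of $S_c$ are complex and positively oriented by Lemma 2(d). Its multiplicity is its density, which equals $\Theta(S,\cdot)$ almost everywhere. Therefore the cycle
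$$\frac1cS_c-\int_c^\infty S_a\,\frac{da}{a^2}=\frac{1}{\Theta(S,\cdot)}\,S_c$$
has multiplicity one. ∎

**Lemma 9.** *Suppose a compact set $\mathcal K\subset B_2$ is covered by open balls whose radii satisfy $\sum r_i^{2q}\le\mu^{2q}$. Then there are a smooth function $h$ and a neighborhood $U$ of $\mathcal K$ such that*
$$|Dh|\le C_n\mu,\qquad\langle dd^ch\rangle\ge1_U-C_n\mu.$$

*Proof.* We may assume the cover is finite. Let $\pi:\mathbb R^{2n}\to\mathbb R^{2q}$ be a coordinate projection, and let $O$ be the union of the projected balls.

By the theorems of Brenier and McCann [Br, Mc], there is a convex function on $\mathbb R^{2q}$ with two properties: its gradient takes values in the closed centered ball of volume $|O|$, and its Hessian has determinant $1$ almost everywhere in $O$. This function is $\mu$-Lipschitz, and its distributional Laplacian is at least $2q$ on $O$. Mollifying gives a smooth convex $\mu$-Lipschitz function $h_\pi$ with $\Delta h_\pi\ge1$ near $\pi(\mathcal K)$.

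Let $h=\sum_\pi h_\pi\circ\pi$. By Cauchy–Binet, on any $2q$-plane some $\pi$ has all singular values at least $1/C_n$. So on a neighborhood $U$ of $\mathcal K$, the trace of $D^2h$ on every $2q$-plane is at least $1/C_n$.

Now $dd^ch=H_h+O(|Dh|)$, where
$$H_h(X,Y)=D^2h(JX,Y)-D^2h(X,JY)$$
is semipositive. On $U$, any $q$ of its eigenvalues have sum at least $1/C_n$. Diagonalizing shows that $H_h\wedge\omega^{q-1}-\omega^q/C_n$ is a sum of products of semipositive forms there. Lemma 2 gives $\langle H_h\rangle\ge1_U/C_n$. Multiply $h$ by a dimensional constant. ∎

## 5. Lowering the dimension

**Proposition 10.** *Let $T$ and $S$ be as above, and suppose that either $S=T$ or $S$ is a holomorphic cycle. Let $0<a'<c$, and assume that $E_{a'}(T)\cap\operatorname{spt}S$ is $\mathcal H^{2q}$-null near $0$. Then, near $0$, there are a $C_n\delta$-positive $(2q-2)$-cycle $S'$ and a number $c'>0$ such that*
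$$E_c(T)\cap\operatorname{spt}S\subset E_{c'}(S').$$

*Proof.* Dilate so that the hypothesis holds on $B_2$. Fix $a\in(a',c)$. Let $f$ and $\tilde f$ be the potentials of $T$ at levels $a$ and $a'$.

**Step 1: $\int_{B_1}\tilde f^{s_0}\le C$ for some $s_0=s_0(n)>0$.**

Apply Lemma 9 to the null set $\mathcal K=E_{a'}(T)\cap\operatorname{spt}S\cap\overline B_{7/4}$, with $\mu$ small. Put
$$\psi=2-|x|^2+\mu^{-1/2}(h-h(0)).$$
On $B_2$, the function $\psi_+$ is supported in $B_{7/4}$, and $\psi\ge\frac12$ on $B_1$. Also $\langle dd^c\psi\rangle\ge1$ on a neighborhood $U$ of $\mathcal K$.

For $s\le\frac12$, Stokes' theorem and Lemma 6 with $\zeta=\psi_+^2$ give
$$\int\tilde f^s\big(3\psi_+^2|d\psi|_S^2+\psi_+^3\langle dd^c\psi\rangle\big)=-s\int\tilde f^{s-1}\psi_+^3\langle d\tilde f\wedge d^c\psi\rangle\le C_ns\int\tilde f^s\psi_+^2|d\psi|_S^2.$$
For small $s=s_0(n)$ it follows that $\int\tilde f^{s_0}\psi_+^3\langle dd^c\psi\rangle\le0$. By (P2), $\tilde f$ is uniformly bounded on $(\operatorname{spt}S\cap\overline B_{7/4})\setminus U$. Hence $\int\tilde f^{s_0}\psi_+^3\le C$.

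**Step 2: the superlevel sets of $f$ are small.**

Let $\mathcal K_L=\{f\ge L\}\cap\operatorname{spt}S\cap\overline B_{1/2}$, where $L\ge L_0$ and $L_0$ is a large constant. The function $m$ is bounded and increasing in $t$. So there is $c_1>0$ such that, with $r=e^{-c_1L}$, every $x\in\mathcal K_L$ satisfies $m(x,t)>a$ for $t\ge\log r$. For such $x$,
$$\|S\|(B_{Kr}(x))\ge r^{2q}/K.$$
This follows from (6) and (9) if $S=T$, and from (H1) if $S$ is holomorphic.

For $x'\in B_{Kr}(x)$, (6) and (7) give
$$m(x',\log\sqrt r)\ge a-Cr^{1/4}\ge(a+a')/2.$$
Thus $\tilde f\ge L/C$ on $B_{Kr}(x)$.

Choose a maximal disjoint family of these balls, with $N$ members. By Step 1,
$$Nr^{2q}\le K\,\|S\|(B_1\cap\{\tilde f\ge L/C\})\le CL^{-s_0}.$$
The tripled balls cover $\mathcal K_L$. So Lemma 9 applies to $\mathcal K_L$ with $\mu=CL^{-s_0/(2q)}$. Call the resulting function $h_L$.

**Step 3: $|\gamma|_S$ is bounded in $L^1_{\rm loc}(B_{1/2},\|S\|)$.**

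Put $\sigma=s_0/(4n)$ and $h=\sum L^\sigma h_L$. The sum is over the finitely many $L=2^jL_0$, $j\ge0$, with $\mathcal K_L\ne\emptyset$. Then
$$|Dh|\le C,\qquad f^\sigma\le C\langle dd^ch\rangle+C'\quad\text{on }\operatorname{spt}S\cap B_{1/2}.$$
Multiply the second inequality by $\zeta^2f^s$, where $\zeta\in C_c^1(B_{1/2})$ and $0\le s<1$. Integrate by parts and apply Lemma 6:
$$\int\zeta^2f^{s+\sigma}\le C\int\zeta^2f^s+C\int|d(\zeta^2f^s)|_S\le C_s\int(\zeta^2+|d\zeta|^2)f^s.$$
Starting from $s=0$, finitely many applications bound $f^{1+\sigma/2}$ in $L^1_{\rm loc}$. Finally,
$$|\gamma|_S\le f^{-1-\sigma/2}|\gamma|_S^2+f^{1+\sigma/2}.$$
Lemma 6 with $s=1-\sigma/2$ completes this step.

**Step 4: construction of $S'$.**

Now let $L=(\log\frac1\varepsilon)^{1/2}$ and $\ell=L/(L+f)$. Put
$$\tilde G=d(\ell\gamma)=\ell G+\frac{\ell}{L+f}\,(df\wedge d^cf-df\wedge\beta).$$
Let $H_G$ be a model of $G$. By (P1) and $f/(L+f)\le1$, the form $\tilde G$ is $C_n\delta$-positive with model
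$$\tilde H=\ell H_G+\frac{\ell}{L+f}\,df\wedge d^cf.$$
So $S_\varepsilon=S\llcorner\tilde G$ is a $C_n\delta$-positive $(2q-2)$-cycle. By Step 3,
$$S_\varepsilon(\zeta\omega_0^{q-1})=-\int\ell\,\langle d\zeta\wedge\gamma\rangle\le C(\zeta).$$
The masses are therefore locally bounded in $B_{1/2}$. Let $S'$ be a weak limit along a sequence $\varepsilon\to0$.

**Step 5: the density of $S'$.**

Let $x_1\in E_c(T)\cap\operatorname{spt}S\cap B_{1/8}$ and $r<1/16$. Choose a cutoff $0\le\zeta\le1$ supported in $B_{2r}(x_1)$, equal to $1$ on $B_r(x_1)$, with $|d\zeta|\le C/r$.

Put $\varrho=e^{-2L/k_0}$ and $v=\varphi(f/L)$, with $\varphi$ as in Lemma 7. For small $\varepsilon$ we have $\varepsilon\le\varrho<r$. By (P3), $v=1$ on $B_\varrho(x_1)$.

Consider $\eta,\Omega,H,\rho$ from §3.1 as objects in $y$ alone, with $x=x_1$, $z=0$, and parameter $\varrho$ in place of $\varepsilon$. We have $\Omega^q(\vec S)\ge0$ everywhere, and $\Omega^q(\vec S)\ge\varrho^{-2q}/C$ on $B_\varrho(x_1)$. By (9) or (H1), there is $c_2>0$, independent of $x_1$ and $r$, such that
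$$c_2\le S(\zeta v\Omega^q)=-S(v\,d\zeta\wedge\eta\wedge\Omega^{q-1})-S(\zeta\,dv\wedge\eta\wedge\Omega^{q-1}).\tag{12}$$

The hypothesis and (5) give $\|S\|(E_a(T)\cap B_2)=0$. So $v\to0$ almost everywhere, by (P2). On $\operatorname{spt}d\zeta$ the other factors are bounded for fixed $r$. Hence the first term on the right of (12) tends to zero.

For the second term, note that $dv\wedge d^cv\le(C/L)\tilde H$, since $dv$ is supported in $\{f\le L\}$. Also $\int\zeta\rho^{-2q}\le C\log(1/\varrho)\le CL$, by (5). Lemma 2 gives
$$|S(\zeta\,dv\wedge\eta\wedge\Omega^{q-1})|^2\le\frac CL\Big(\int\zeta\,\tilde H\wedge H^{q-1}(\vec S)\Big)\int\zeta\rho^{-2q}\le C\,S_\varepsilon(\zeta\Omega^{q-1}).$$
Finally,
$$S_\varepsilon(\zeta\Omega^{q-1})\le Cr^{2-2q}\|S_\varepsilon\|(\overline B_{2r}(x_1)).$$
This is immediate for $q=1$. For $q\ge2$ it follows from $S_\varepsilon(\zeta\Omega^{q-1})=-S_\varepsilon(d\zeta\wedge\eta\wedge\Omega^{q-2})$.

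Letting $\varepsilon\to0$ gives $\|S'\|(\overline B_{2r}(x_1))\ge r^{2q-2}/C$, with $C$ independent of $r$ and $x_1$. Hence $\Theta(S',x_1)\ge c'>0$. ∎

## 6. Proofs of Theorems A, B and D

Let $\delta_1(n)$ be small enough that §§2–5 apply for every $\delta\le\delta_1$. Let $C_*\ge1$ be the dimensional constant in Proposition 10. Choose the coordinates of §3 with $\delta=\delta_1C_*^{-n}$.

**Lemma 11.** *If $S$ is a $C_*^{n-q}\delta$-positive $2q$-cycle and $c>0$, then near $0$ the set $E_c(S)$ is contained in a subvariety of dimension $\le q$.*

*Proof.* We use induction on $q$. For $q=0$, $S$ is a measure, and its atoms of mass at least $c$ form a locally finite set.

For $q\ge1$, let $S_1=S\llcorner E_{c/2}(S)$ and $S_2=S-S_1$. Both are cycles by Lemma 7, and $\operatorname{spt}S_1$ is a subvariety by Lemma 8. By locality,
$$E_c(S)\subset\operatorname{spt}S_1\cup E_c(S_2).$$
The set $E_{c/2}(S_2)$ lies in $E_{c/2}(S)$, so it is $\|S_2\|$-null. By (10) it is $\mathcal H^{2q}$-null. Apply Proposition 10 with both currents equal to $S_2$. It gives $E_c(S_2)\subset E_{c'}(S')$ near $0$, and the induction hypothesis applies to $S'$. ∎

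### Proof of Theorem A

Let $E=E^1\cap\dots\cap E^k$, where $E^i=E_{c_i}(T_i)$ and each $T_i$ is a positive cycle. We prove the following by downward induction on $q$:

> Near $0$ there are subvarieties $\mathcal V,\mathcal W$ with $\mathcal V\subset E\subset\mathcal V\cup\mathcal W$ and $\dim\mathcal W\le q$.

For $q=n$, take $\mathcal V=\emptyset$ and $\mathcal W=M$.

Suppose the statement holds for some $q\ge1$. Let $Z$ be one of the $q$-dimensional cycles making up $\mathcal W$. Decompose
$$Z=Z\llcorner E+\sum_iZ_i,\qquad Z_i=Z\llcorner\big((E^1\cap\dots\cap E^{i-1})\setminus E^i\big).$$
By repeated use of Lemma 7, all these pieces are holomorphic cycles near $0$. The support of $Z\llcorner E$ lies in $E$, and we add it to $\mathcal V$.

For $a<c_i$, the currents $Z_i\llcorner E_a(T_i)$ are holomorphic cycles on a fixed neighborhood of $0$. Their masses on compact sets tend to zero as $a\uparrow c_i$. By (H1), one of them vanishes near $0$. For that $a$, (H1) shows that $E_a(T_i)\cap\operatorname{spt}Z_i$ is $\mathcal H^{2q}$-null near $0$.

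Proposition 10 and Lemma 11 now place $E^i\cap\operatorname{spt}Z_i$ in a subvariety of dimension $\le q-1$. Doing this for each $Z$ and each $i$ proves the statement for $q-1$.

For $q=0$, the germ of $E$ is $\mathcal V$ or $\mathcal V\cup\{0\}$. The origin was arbitrary, so $E$ is a subvariety. The bound $\dim E_c(T)\le p$ follows from (10). ∎

### Proof of Theorem B

Part 1 follows from Theorem A, since $\operatorname{spt}Z=E_1(Z)$.

For part 2, the constancy theorem shows that the singular set depends only on $\operatorname{spt}Z$. By Lemma 8 we may therefore assume that $Z$ has multiplicity one. Its density is then $1$ at regular points and $\mathcal H^{2q}$-almost everywhere on the support. By (H2), $\operatorname{Sing}Z=E_{1+\varepsilon_A}(Z)$. This is an $\mathcal H^{2q}$-null subvariety, so it has dimension $\le q-1$.

For part 3, let $\mathcal V_{p-1}$ be the closed set of points of $\mathcal V$ near which $\mathcal V$ is not a smooth almost complex submanifold of dimension $p$. Locally write $\mathcal V=\operatorname{spt}Z\cup\bigcup_i\operatorname{spt}Z_i$, where $Z$ has dimension $p$ and the $Z_i$ have smaller dimension. By Lemma 7 we may replace $Z_i$ by $Z_i-Z_i\llcorner\operatorname{spt}Z$.

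Every point of $\operatorname{spt}Z_i$ is then a limit of points of $\mathcal V\setminus\operatorname{spt}Z$. Hence
$$\mathcal V_{p-1}=\operatorname{Sing}Z\cup\bigcup_i\operatorname{spt}Z_i.$$
By part 2, this is a subvariety of dimension $\le p-1$. Iterate. ∎

### Proof of Theorem D

The form $u^*\omega_N$ is a closed semipositive $(1,1)$-form with locally integrable coefficients. It defines a positive $(2n-2)$-cycle $T_u$ with $\|T_u\|=\frac12|du|^2\,d\mathrm{vol}$.

We use Wang's $\varepsilon$-regularity theorem [W], combined with almost monotonicity (see [CR, C]). It says that locally there is $c>0$ such that $u$ is smooth near every point where $\Theta(T_u,\cdot)<c$. The density vanishes at smooth points. So locally $\operatorname{Sing}u=E_c(T_u)$, which is a subvariety of dimension $\le n-1$.

This set has zero volume, so it is $\|T_u\|$-null. By (10) it is $\mathcal H^{2n-2}$-null. Its dimension is therefore at most $n-2$. ∎

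The map $[z_1:z_2]$ from $\mathbb C^n$ to $\mathbb{CP}^1$ shows that this dimension is sharp.

## 7. Proof of Theorem C

We use the construction of [B1]. The almost complex structure it produces is orthogonal for the original metric, so we can keep that metric and all densities.

After taking a product with $\mathbb R$ if necessary, assume the manifold has even dimension. Write $\varpi(X,Y)=g(BX,Y)$. Then $B$ is skew-adjoint, and the spectrum of $-B^2$ lies in $[0,1]$.

Given $x_0$, choose a number in $(0,1)$ outside the spectrum at $x_0$. Near $x_0$, the eigenspaces with eigenvalues above this number span a smooth $B$-invariant subbundle. On it set $J=B(-B^2)^{-1/2}$. Its orthogonal complement has even rank, and we extend $J$ there by any local orthogonal complex structure. Then $J$ is smooth and $g$-orthogonal, and $J=B$ on $F_x=\ker(B_x^2+1)$.

On an oriented $2p$-plane, $\varpi$ has a normal form $\sum\mu_j\,e^{2j-1}\wedge e^{2j}$ with $|\mu_j|\le1$. If the plane is calibrated, then $\prod\mu_j=1$, and we can choose the oriented orthonormal basis so that every $\mu_j=1$. Since $|B|\le1$, this forces $Be_{2j-1}=e_{2j}$ and $Be_{2j}=-e_{2j-1}$. So every calibrated plane is a positively oriented $J$-complex plane inside $F_x$.

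The polar vector of $T$ is a convex combination of calibrated planes. Hence $T$ is a positive cycle for $J$, and $\|T\|$ is its mass measure. By Theorem A, $E_c(T)$ is locally a finite union of supports of $J$-holomorphic cycles $Z$.

It remains to show that each $Z$ is semi-calibrated by the corresponding power of $\varpi$. Since $J=B$ on $F_x$, it suffices to prove that the tangent plane $P$ at a regular point $x$ of $Z$ lies in $F_x$.

Let $T_\infty$ be a blow-up limit of $T$ at $x$. It is calibrated by the constant form $\varpi_x^p/p!$, and the mass measures converge. By (5) and (9),
$$\|T_\infty\|(B_R)\le CR^{2p},\qquad\Theta(T_\infty,y)\ge c_3>0\quad(y\in P).$$

Suppose $P\not\subset F_x$. For any $k$, choose $y_1,\dots,y_k\in P$ that are distinct modulo $F_x$. Choose cutoffs $0\le\zeta_i\le1$ with disjoint supports, invariant under translation by $F_x$, with $\zeta_i=1$ near $y_i$. Since $\vec T_\infty\in\Lambda_{2p}F_x$, each $\zeta_iT_\infty$ is a calibrated cycle. By monotonicity, its density at infinity is at least $c_3$. Summing gives $kc_3\le C$ for every $k$, a contradiction. ∎
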